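\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1 (#2):}}

\begin{document}

\title[Piecewise Korn and rigidity inequalities]{Piecewise Korn and rigidity inequalities in arbitrary dimension with optimal growth of the constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
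We prove the piecewise Korn inequality in $GSBD^p$ in every dimension and for every $1<p<\infty$, with the same exponent on both sides. Given a crack $J$ and $\theta\in(0,1]$, we cut the body along an additional surface of area at most $\theta\Hd(J)$ so that Korn's inequality holds on each piece, with a uniform constant, for all displacements which jump only on $J$. The nonlinear rigidity estimate of Friesecke, James and M\"uller holds on the same pieces. The constant is at most $\exp(C\log^2(2/\theta))$, and an example shows that this growth is optimal up to the value of $C$. As an application we obtain a jump transfer lemma for linearized elasticity in arbitrary dimension.
\end{abstract}

\maketitle

\section{Introduction}

In the variational theory of brittle fracture \cite{FM}, a displacement $u$ of a linearly elastic body $\Omega\subset\R^d$ has an energy of the type
\[
\int_\Omega |e(u)|^p\,dx+\Hd(J_u),
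\]
where $e(u)$ is the symmetric part of $\nabla u$ and $J_u$ is the jump set. The energy space is Dal Maso's space $GSBD^p(\Omega)$ \cite{DM}. In finite elasticity, $|e(u)|$ is replaced by $\dist(\nabla u,SO(d))$ and one works in $GSBV^p(\Omega;\R^d)$. Without cracks, these bulk terms control the distance of $\nabla u$ from a constant matrix, by Korn's inequality and by the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}. A cracked body may fall apart, so one can only hope for one matrix per fragment. Chambolle, Giacomini and Ponsiglione \cite{CGP} proved that $u$ is indeed piecewise rigid if the bulk term vanishes. A quantitative version must allow for cuts which are not part of the crack, since a thin strip between two cracks bends at almost no cost. The question is how much additional surface is needed.

The basic result in this direction is Friedrich's \emph{piecewise Korn inequality} \cite[Theorem 2.1]{Fr18}. For $d=2$ and $u\in GSBD^2(\Omega)$ it provides a partition with boundary length at most $c(\mathcal H^1(J_u)+\mathcal H^1(\partial\Omega))$ and a piecewise infinitesimal rigid motion $a$ such that $\|\nabla u-\nabla a\|_{L^q}\le C\|e(u)\|_{L^2}$, for any given $q<2$. An extension to $GSBD^p$ and $q<p$ is sketched in \cite[Remark 5.6]{Fr18}. The critical case $q=p$ and the case $d\ge3$ are left open there. Friedrich and Solombrino \cite{FSo} showed, again in the plane, that the additional length can be made arbitrarily small if one settles for $q=1$. This is the key to their existence theorem for planar quasistatic crack growth.

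Korn inequalities with the critical exponent are available outside an exceptional set, and are informative when the jump set is small. After the works \cite{CCF,Fr17,CFI}, Cagnetti, Chambolle and Scardia \cite{CCS} established such an inequality for all $d$ and $p$. In the nonlinear setting, Friedrich and Schmidt \cite{FSc} obtained a planar piecewise rigidity estimate for a modification of the deformation, with a loss of a small power of the energy in the bound for the gradient. We refer to \cite{Co} for a recent account of Korn and rigidity inequalities. To our knowledge, no piecewise inequality for the gradient was known for $d\ge3$, and none with the critical exponent for $d=2$.

The purpose of this paper is to remove these restrictions. Theorem \ref{th:main} gives the linear and the nonlinear inequality for all $d\ge2$ and all $1<p<\infty$, without loss in the exponent and with additional surface at most $\theta\Hd(J_u)$. The partition is determined by the crack and $\theta$, and serves all functions and all exponents simultaneously. We also determine the price of a small $\theta$. Thin strips suggest a constant of order $1/\theta$, but no power of $1/\theta$ suffices: the logarithm of the best constant is of the exact order $\log^2(1/\theta)$, see Theorem \ref{th:opt}.

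The proof in \cite{Fr18} rests on a decomposition of planar sets into John domains \cite{FrJ}. We use a weaker notion. A piece is called \emph{regular} if its crack has bounded upper density and the cracked piece satisfies a relative isoperimetric inequality. A partition into regular pieces is found, after isolating the regions of high crack density, by maximizing a small multiple of $\sum_j|P_j|^{(d-1)/d}$ minus the area of the new cuts. The second ingredient is a \emph{separation property}: if the elastic energy is very small, then regions where $\nabla u$ takes different values can be separated by a surface lying almost entirely in $J_u$. On a regular piece the isoperimetric inequality excludes such surfaces unless one of the regions is small, and a level set argument turns this into the $L^p$ estimate. We prove the separation property twice. A compactness argument gives it without a rate, and hence gives the main inequality for $\theta=1$. This case reduces the problem to a linkage of rigid bodies, for which a bisection argument yields the optimal rate.

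Several ingredients have well-known ancestors. Squares of high crack density are removed from small to large scales in \cite[Theorem 5.2]{Fr18}, and cracks are detected through level sets in \cite{FL}. That quasiminimality of a boundary forces good connectivity is a theme of \cite{DS}. Cutting along sparse cuts and growing balls in a graph are standard in graph partitioning \cite{LR}. The level set argument is of good-$\lambda$ type, as in \cite{CP}, and the passage from isoperimetric to Sobolev and trace inequalities follows Maz'ya \cite{Ma}.

Section \ref{sec:main} contains the statements and Section \ref{sec:prep} the results which we quote. The partition is constructed in Section \ref{sec:part}, and the inequalities are proved in Section \ref{sec:korn}. The optimality of the constant and the applications are treated in Section \ref{sec:further}.

\section{Main results}\label{sec:main}

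\subsection{Piecewise Korn and rigidity inequalities}

Throughout, $d\ge2$. A \emph{crack} is a countably $\Hd$-rectifiable Borel set of finite $\Hd$-measure. Inclusions between cracks are understood up to $\Hd$-null sets. A \emph{Caccioppoli partition} of a bounded set is a finite or countable partition $(P_j)_j$, up to a Lebesgue null set, with $\sum_j\Hd(\partial^*P_j)<\infty$. An affine map $a(x)=Ax+b$ is a \emph{rigid motion} if $A\in SO(d)$, and an \emph{infinitesimal rigid motion} if $A\in\R^{d\times d}_{\rm skew}$.

\begin{theorem}\label{th:main}
Let $\Omega\subset\R^d$ be a bounded, connected Lipschitz domain, $J\subset\Omega$ a crack and $\theta\in(0,1]$. Then there is a Caccioppoli partition $(P_j)_j$ of $\Omega$ with
\begin{equation}\label{eq:budget}
\Hd\Big(\bigcup\nolimits_j(\partial^*P_j\cap\Omega)\setminus J\Big)\le\theta\,\Hd(J)
\end{equation}
such that the following holds for every $p\in(1,\infty)$, with $C=C(\Omega,p)$ and
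\[
C_\theta=\exp\big(C\log^2(2/\theta)\big).
\]

(1) For every $u\in GSBD^p(\Omega)$ with $J_u\subset J$ there are infinitesimal rigid motions $a_j(x)=A_jx+b_j$ with
\begin{equation}\label{eq:korn}
\|\nabla u-A_j\|_{L^p(P_j)}\le C_\theta\|e(u)\|_{L^p(P_j)}\quad\text{for all } j.
\end{equation}

(2) For every $u\in GSBV^p(\Omega;\R^d)$ with $J_u\subset J$ there are rigid motions $a_j(x)=A_jx+b_j$ with
\begin{equation}\label{eq:rig}
\|\nabla u-A_j\|_{L^p(P_j)}\le C_\theta\|\dist(\nabla u,SO(d))\|_{L^p(P_j)}\quad\text{for all } j.
\end{equation}

In both cases the translations can be chosen so that $v:=u-\sum_ja_j\chi_{P_j}$ belongs to $SBV^p(\Omega;\R^d)$ and
\begin{equation}\label{eq:lower}
\|v\|_{L^p(P_j)}\le C\theta^{-1}|P_j|^{\frac1d}\|\nabla v\|_{L^p(P_j)},\qquad |Dv|(\Omega)\le C\theta^{-d-1}\|\nabla v\|_{L^1(\Omega)}.
\end{equation}
\end{theorem}

The growth of $C_\theta$ cannot be improved, even if the partition may depend on $u$, the matrices are arbitrary, and only the estimate summed over $j$ is required.

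\begin{theorem}\label{th:opt}
Let $\Omega\subset\R^d$ be nonempty, open and bounded, and let $p\in(1,\infty)$. There is $c=c(d,p)>0$ such that for each $\theta\in(0,c)$ one can find $u\in SBV^p(\Omega;\R^d)$ with
\[
\Big\|\nabla u-\sum\nolimits_jA_j\chi_{P_j}\Big\|_{L^p(\Omega)}>\exp\big(c\log^2(1/\theta)\big)\|e(u)\|_{L^p(\Omega)}
\]
for all Caccioppoli partitions satisfying \eqref{eq:budget} with $J=J_u$ and all $A_j\in\R^{d\times d}$. The same statement holds with $\dist(\nabla u,SO(d))$ in place of $e(u)$.
\end{theorem}

\begin{rem}
We add some comments.
\begin{itemize}
\item[(i)] The range of $p$ is optimal. For $J=\emptyset$ the partition is trivial, and both inequalities are known to fail for $p=1$ and $p=\infty$, see \cite{Or,Co}. We do not address weak-type estimates for $p=1$.
\item[(ii)] Let $P_1$ be the largest piece and $\omega=\Omega\setminus P_1$. Then $\Hd(\partial^*\omega\cap\Omega)\le2\Hd(J)$, and the relative isoperimetric inequality gives $|\omega|\le C\Hd(J)^{d/(d-1)}$. Thus \eqref{eq:korn} contains the Korn inequality for small jump sets of \cite{CCS}, and \eqref{eq:rig} gives its nonlinear counterpart.
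\item[(iii)] In contrast to \cite{FSc}, the deformation in (2) is not modified and no bound on $\|\nabla u\|_\infty$ is assumed. Thin strips are dealt with by cutting them into short pieces.
\end{itemize}
\end{rem}

\subsection{Applications}

If $\partial\Omega$ is counted as part of the crack, the constant becomes independent of the domain. For $d=p=2$ and $\theta=1$ the following statement implies \cite[Theorem 2.1]{Fr18} and extends it to the critical exponent.

\begin{corollary}\label{cor:infty}
Let $\Omega\subset\R^d$ be a bounded open set with Lipschitz boundary, $p\in(1,\infty)$, $\theta\in(0,1]$ and $u\in GSBD^p(\Omega)$. Set $\rho=\theta(\Hd(J_u)+\Hd(\partial\Omega))$. Then there are a Caccioppoli partition $(P_j)_j$ of $\Omega$ with $\Hd(\bigcup_j(\partial^*P_j\cap\Omega)\setminus J_u)\le\rho$ and infinitesimal rigid motions $a_j$ such that $v=u-\sum_ja_j\chi_{P_j}\in SBV^p(\Omega;\R^d)$ and
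\[
\|\nabla v\|_{L^p(\Omega)}+\rho\,|\Omega|^{\frac1p-1}\|v\|_{L^\infty(\Omega)}\le\exp\big(C\log^2(2/\theta)\big)\|e(u)\|_{L^p(\Omega)},\qquad C=C(d,p).
\]
\end{corollary}

The jump transfer lemma of Francfort and Larsen \cite{FL} was extended to $GSBD^2$ in the plane in \cite{FSo}. Theorem \ref{th:main} reduces it to the $SBV$ case in any dimension. We state the version without boundary conditions and do not pursue the evolution problem here.

\begin{corollary}\label{cor:jt}
Let $\Omega$ and $p$ be as in Theorem \ref{th:main}. Let $u_k,u\in GSBD^p(\Omega)$ with $u_k\to u$ in measure and $\sup_k(\|e(u_k)\|_{L^p(\Omega)}+\Hd(J_{u_k}))<\infty$. Then for every $\phi\in GSBD^p(\Omega)$ there are $\phi_k\in GSBD^p(\Omega)$ with $\phi_k\to\phi$ in measure, $e(\phi_k)\to e(\phi)$ in $L^p(\Omega)$ and
\[
\Hd\big((J_{\phi_k}\setminus J_{u_k})\setminus(J_\phi\setminus J_u)\big)\to0.
\]
\end{corollary}

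\section{Preparations}\label{sec:prep}

\subsection{Sets of finite perimeter}

We set $\alpha=\frac{d-1}{d}$. Balls are open, and matrices carry the Euclidean norm. By $E^1$ we denote the points of density one of $E$ and by $\partial^*E$ its essential boundary. We use the following facts from \cite[Chapters 3 and 4]{AFP}.

A set of finite perimeter has density $\frac12$ at $\Hd$-a.e.\ point of its essential boundary. Hence pairwise disjoint sets $E_i$ of finite perimeter satisfy
\begin{equation}\label{eq:two}
\sum\nolimits_i\Hd(\partial^*E_i\cap S)\le2\Hd(S)\quad\text{for all Borel sets }S.
\end{equation}
If $(E_i)_i$ is a Caccioppoli partition of a set $D$ of finite perimeter, then $\Hd$-a.e.\ point of $D^1$ lies either in one of the sets $E_i^1$ or in exactly two of the sets $\partial^*E_i$.

Consider Caccioppoli partitions $(E_i^k)_i$ of $D$, ordered by decreasing volume, with bounded total perimeter. By the isoperimetric inequality,
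\begin{equation}\label{eq:tail}
\sum\nolimits_{i>m}|E_i^k|\le(|D|/m)^{\frac1d}\sum\nolimits_i|E_i^k|^\alpha\le Cm^{-\frac1d}
\end{equation}
uniformly in $k$. Along a subsequence, each $E_i^k$ therefore converges in measure to a set $E_i$, and $(E_i)_i$ is a Caccioppoli partition of $D$. Finally, for a crack $K$ the map $E\mapsto\Hd(\partial^*E\setminus K)$ is lower semicontinuous with respect to convergence in measure. For compact $K$ this is the lower semicontinuity of the perimeter in an open set, and the general case follows by approximating $K$ from inside.

\subsection{(G)SBV and GSBD functions}

For the definitions we refer to \cite{AFP,DM}. The superscript $p$ means that $\Hd(J_u)<\infty$ and that $\nabla u$, respectively $e(u)$, is in $L^p$. The space $GSBV^p$ is a vector space \cite{DFT} and is stable under multiplication by characteristic functions of sets of finite perimeter. Functions in $GSBD^p$ have an approximate gradient almost everywhere \cite{CCS}, whose symmetric part is $e(u)$. In the next three theorems, $\Omega$ is a bounded open set with Lipschitz boundary and $1<p<\infty$.

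\begin{theorem}[{\cite[Theorem 4.36]{AFP}, \cite[Theorem 2.8]{DFT}}]\label{th:amb}
Let $u_k\in GSBV^p(\Omega;\R^d)$ be such that $\|u_k\|_{L^1}+\|\nabla u_k\|_{L^p}+\Hd(J_{u_k})$ is bounded. Then a subsequence converges a.e.\ to some $u\in GSBV^p(\Omega;\R^d)$, with $\nabla u_k\rightharpoonup\nabla u$ in $L^p$ and $\Hd(J_u\setminus K)\le\liminf_k\Hd(J_{u_k}\setminus K)$ for every crack $K$. If $(u_k)_k$ is bounded in $L^\infty$, then $u\in SBV^p(\Omega;\R^d)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CC}}]\label{th:dense}
For every $u\in GSBD^p(\Omega)$ there are bounded functions $u_k\in SBV^p(\Omega;\R^d)$ with $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$ and $\Hd(J_{u_k}\triangle J_u)\to0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.3]{Fr18}}]\label{th:poinc}
For $u\in GSBV^p(\Omega;\R^d)$ and $\rho>0$ there are a Caccioppoli partition $(P_j)_j$ of $\Omega$ with $\Hd(\bigcup_j(\partial^*P_j\cap\Omega)\setminus J_u)\le\rho$ and vectors $b_j$ such that $v=u-\sum_jb_j\chi_{P_j}\in SBV^p(\Omega;\R^d)$ and $\|v\|_{L^\infty}\le C(d)\rho^{-1}\|\nabla u\|_{L^1}$.
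\end{theorem}

\subsection{Rigid motions}

To treat both inequalities together, we let $\W$ be either $\R^{d\times d}_{\rm skew}$ or $SO(d)$. An affine map with gradient in $\W$ is called a \emph{motion}. In the first case $\dist(\nabla u,\W)=|e(u)|$.

\begin{theorem}\label{th:classical}
(i) Let $1<s<\infty$ and let $Q$ be a cube. For each $v\in W^{1,s}(Q;\R^d)$ there is $A\in\W$ with $\|\nabla v-A\|_{L^s(Q)}\le C(d,s)\|\dist(\nabla v,\W)\|_{L^s(Q)}$.

(ii) Let $B$ be a ball and $u\in SBV(B;\R^d)$ with $\Hd(J_u)<\infty$ and $\nabla u\in\W$ a.e. Then $u=\sum_ja_j\chi_{E_j}$ for a Caccioppoli partition $(E_j)_j$ of $B$ and motions $a_j$.
\end{theorem}

Part (i) is Korn's inequality, respectively the estimate of \cite{FJM} (see \cite{CS} for $s\ne2$). Part (ii) is proved in \cite{CGP} for both choices of $\W$.

\begin{lemma}\label{lem:hinge}
Let $a,a'$ be motions with gradients $A\ne A'$. Then $A-A'$ has rank at least two, and there is an affine subspace $\Pi$ of dimension $d-2$ with
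\[
|a(x)-a'(x)|\ge d^{-\frac12}|A-A'|\dist(x,\Pi)\quad\text{for all }x\in\R^d.
\]
\end{lemma}

\begin{proof}
The real normal forms of skew matrices and of rotations show that the nonzero singular values of $A-A'$ come in equal pairs. So the two largest ones are at least $d^{-1/2}|A-A'|$. Let $\Pi$ be the set where the components of $a-a'$ along two corresponding left singular vectors vanish.
\end{proof}

\section{Partitions into regular sets}\label{sec:part}

In this section $C$ depends only on $d$, except in Lemma \ref{lem:sob}, where it may also depend on $p$.

\subsection{Regular sets}

Let $P$ be a bounded set of finite perimeter with $|P|>0$ and let $J$ be a crack. We write $\overline P$ for the support of the measure $\chi_P\mathcal L^d$ and put
\[
K(P,J)=\partial^*P\cup(J\cap P^1).
\]
For $E\subset P$ we have $\partial^*E\setminus K(P,J)=(\partial^*E\cap P^1)\setminus J$. By $\V^p(P,J)$ we denote the functions $u\colon P\to\R^d$ whose extension by zero belongs to $GSBV^p(\R^d;\R^d)$ and has its jump set in $K(P,J)$.

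\begin{definition}
Let $M\ge1$ and $K=K(P,J)$. The set $P$ is \emph{$M$-regular relative to $J$} if for all balls $B_r(x)$ and all $E\subset P$ of finite perimeter
\begin{align}
\Hd(K\cap B_r(x))&\le Mr^{d-1},\label{eq:R1}\\
\min\{|E|,|P\setminus E|\}^\alpha&\le M\,\Hd(\partial^*E\setminus K).\label{eq:R2}
\end{align}
\end{definition}

This notion is invariant under dilations. A bounded, connected Lipschitz domain is $M$-regular relative to $\emptyset$ for some $M$.

\begin{lemma}\label{lem:geo}
Let $P$ be $M$-regular relative to $J$, let $K=K(P,J)$, and let $E\subset P$ have finite perimeter.
\begin{itemize}
\item[(i)] We have $\diam\overline P\le2dM|P|^{1/d}$, and $|P\cap B_r(x)|\ge\min\{\frac12|P|,(\frac{r}{dM})^d\}$ for $x\in\overline P$.
\item[(ii)] If $|E\cap B_r(x)|\le\min\{\frac12|P|,(\frac r{4dM})^d\}$, then
\[
|E\cap B_{r/2}(x)|^\alpha\le2M\,\Hd\big((\partial^*E\cap B_r(x))\setminus K\big).
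\]
\item[(iii)] If $|E|\le\frac12|P|$, then $\Hd(\partial^*E)\le CM^{d+1}\Hd(\partial^*E\setminus K)$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $V(s)=|E\cap B_s(x)|$ and $\beta=\Hd((\partial^*E\cap B_r(x))\setminus K)$. By \eqref{eq:R2} for $E\cap B_s(x)$,
\[
\min\{V(s),|P|-V(s)\}^\alpha\le M(\beta+V'(s))\quad\text{for a.e. }s<r.
\]
For $E=P$ and $x\in\overline P$ we have $\beta=0$ and $V>0$, and integration gives (i). If (ii) failed, we would have $0<V^\alpha\le2MV'$ on $(r/2,r)$. Then $V(r)^{1/d}>r/(4dM)$, contrary to the assumption.

For (iii), let $x$ be a point where $E$ has density $\frac12$, and let $r$ be the smallest radius with $|E\cap B_r(x)|=(\frac r{4dM})^d$. Then $|E\cap B_{r/2}(x)|\ge(\frac r{8dM})^d$, and (ii) yields
\[
r^{d-1}\le CM^d\,\Hd\big((\partial^*E\cap B_r(x))\setminus K\big).
\]
By Vitali's lemma there are disjoint such balls whose fivefold enlargements cover $\Hd$-almost all of $\partial^*E$. Summing \eqref{eq:R1} over the enlarged balls bounds $\Hd(\partial^*E\cap K)$ as claimed.
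\end{proof}

\begin{lemma}\label{lem:sob}
Let $P$ be $M$-regular relative to $J$ and $u\in\V^p(P,J)$. Then there is $b\in\R^d$ such that $v=(u-b)\chi_P\in SBV(\R^d;\R^d)$ and
\[
\|v\|_{L^p(P)}\le CM|P|^{\frac1d}\|\nabla u\|_{L^p(P)},\qquad|Dv|(\R^d)\le CM^{d+1}\|\nabla u\|_{L^1(P)}.
\]
\end{lemma}

\begin{proof}
Let the components of $b$ be medians of the components of $u$ on $P$. Let $z$ be a bounded truncation of the positive or negative part of a component of $v$. The sets $E_t=\{z>t\}$, $t>0$, lie in $P$ and have volume at most $\frac12|P|$. The coarea formula gives $\int_0^\infty\Hd(\partial^*E_t\setminus K)\,dt=\|\nabla z\|_{L^1}$, where $K=K(P,J)$. By \eqref{eq:R2} and Lemma \ref{lem:geo}(iii),
\[
\|z\|_{L^{1/\alpha}}\le\int_0^\infty|E_t|^\alpha\,dt\le M\|\nabla z\|_{L^1},\qquad|Dz|(\R^d)\le CM^{d+1}\|\nabla z\|_{L^1}.
\]
The first estimate applies to $z^p$ as well, and H\"older's inequality gives $\|z\|_{L^p}\le pM|P|^{1/d}\|\nabla z\|_{L^p}$. Removing the truncation, we obtain both estimates. In particular $v\in BV\cap GSBV\subset SBV$.
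\end{proof}

\subsection{Construction of the partition}

We allow the initial set to be cracked already. This is needed for the density argument in Section \ref{sec:density}.

\begin{theorem}\label{th:part}
Let $D$ be $M_0$-regular relative to $J_0$, let $\Gamma$ be a crack, $J=J_0\cup\Gamma$ and $\theta\in(0,1]$. Then there is a Caccioppoli partition $(P_j)_j$ of $D$ into sets which are $CM_0\theta^{-1}$-regular relative to $J$, such that
\[
\Hd\Big(\bigcup\nolimits_j(\partial^*P_j\cap D^1)\setminus J\Big)\le\theta\,\Hd(\Gamma).
\]
\end{theorem}

\begin{proof}
Let $K_0=K(D,J_0)$ and let $\mu$ be the restriction of $\Hd$ to $\Gamma$. Set $L=C_1\theta^{-1}$ and $\eps=\theta/(C_1M_0)$, where $C_1=C_1(d)$ is large.

\step{I}{Cubes of high density} Fix a half-open cube $Q_0$ containing $\overline D$ in its interior, such that $\mu$ vanishes on the boundaries of all its dyadic subcubes. In this step all cubes are dyadic subcubes of $Q_0$, and $\ell(Q)$ is the side length of $Q$. Given a family $\cS$ of cubes and any cube $Q$, let $\cS(Q)$ be the maximal ones among the cubes of $\cS$ strictly contained in $Q$, and put
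\[
U_Q=Q\setminus\bigcup\nolimits_{Q'\in\cS(Q)}Q',\qquad m_\cS(Q)=\mu(U_Q)+\sum\nolimits_{Q'\in\cS(Q)}\ell(Q')^{d-1}.
\]
We claim that $\cS$ can be chosen with
\begin{equation}\label{eq:cubes}
(L-1)\sum\nolimits_{Q\in\cS}\ell(Q)^{d-1}\le\Hd(\Gamma),\qquad m_\cS(Q)\le2L\,\ell(Q)^{d-1}\ \text{ for all cubes }Q.
\end{equation}

For $n\in\mathbb N$, run through the generations $n,n-1,\dots,0$ and put $Q$ into $\cS_n$ if $m_{\cS_n}(Q)\ge L\ell(Q)^{d-1}$. This condition involves only earlier choices. A cube $Q$ contributes $\ell(Q)^{d-1}$ to the value of $m_{\cS_n}$ at its parent if it is selected, and $m_{\cS_n}(Q)<L\ell(Q)^{d-1}$ otherwise. This gives the second inequality for all cubes of generation less than $n$. Each selection lowers the contribution by at least $(L-1)\ell(Q)^{d-1}$. This gives the first inequality, and also $m_{\cS_n}\le\mu$.

Pass to a subsequence along which the membership of each cube in $\cS_n$ is eventually constant, and let $\cS$ be the limit family. Each cube of $\cS(Q)$ lies in $\cS_n(Q)$ for large $n$. At $\mu$-a.e.\ point $x$ the upper $(d-1)$-density of $\mu$ is at most one. So all sufficiently small cubes $Q'\ni x$ satisfy $\mu(Q')<L\ell(Q')^{d-1}$ and belong to no $\cS_n$. Hence $\mu$-a.e.\ $x\in U_Q$ lies in the corresponding set formed with $\cS_n$ for large $n$. Now \eqref{eq:cubes} follows from Fatou's lemma. In particular,
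\begin{equation}\label{eq:cubecost}
\sum\nolimits_{Q\in\cS}\Hd(\partial Q)\le\tfrac\theta2\Hd(\Gamma).
\end{equation}

Since $\sum_{Q\in\cS}|Q|<\infty$, the sets $D_Q=D\cap U_Q$ with $Q\in\cS\cup\{Q_0\}$ partition $D$ up to a null set. We discard those of measure zero. The set $K_Q=K(D_Q,J)$ does not meet $\partial Q_0$ and satisfies
\[
K_Q\subset K_0\cup N_Q,\qquad N_Q:=(\Gamma\cap U_Q)\cup\partial Q\cup\bigcup\nolimits_{Q'\in\cS(Q)}\partial Q'.
\]
For every cube $R$ we have $\Hd(N_Q\cap\overline R)\le CL\ell(R)^{d-1}$. Indeed, if $R\supset Q$, we use \eqref{eq:cubes} for $Q$. If $R\subsetneq Q$ is not contained in a cube of $\cS(Q)$, then $\cS(R)$ consists of the cubes of $\cS(Q)$ inside $R$, and we use \eqref{eq:cubes} for $R$. In the remaining cases $N_Q\cap\overline R\subset\partial R$. Together with \eqref{eq:cubecost} we obtain
\begin{equation}\label{eq:KQ}
\Hd(K_Q\cap B_r(x))\le(M_0+CL)r^{d-1},\qquad\sum\nolimits_Q\Hd(K_Q\setminus K_0)\le2\Hd(\Gamma).
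\end{equation}

\step{II}{A maximization problem} Fix $Q$ and write $K=K_Q$. For a Caccioppoli partition $(E_i)_i$ of $D_Q$ we set $\Sigma=\bigcup_i\partial^*E_i\setminus K$ and
\[
\mathcal F((E_i)_i)=\sum\nolimits_i\big(\eps|E_i|^\alpha-\Hd(\partial^*E_i\setminus K)\big)=\eps\sum\nolimits_i|E_i|^\alpha-2\Hd(\Sigma).
\]
We show that $\mathcal F$ has a maximizer. The isoperimetric inequality and \eqref{eq:two} give $\sum_i|E_i|^\alpha\le C(\Hd(\Sigma)+\Hd(K))$. As $\eps$ is small, $\mathcal F$ is bounded above and an ordered maximizing sequence $(E_i^k)_i$ has bounded total perimeter. We may assume that it converges to a Caccioppoli partition $(E_i)_i$. Each term of the first sum is upper semicontinuous, so only the tails have to be controlled.

Let $\delta>0$. Choose $K'\subset K$ with $\Hd(K\setminus K')\le\delta$ which is a finite disjoint union of compact subsets of $C^1$ hypersurfaces. Every point has a neighborhood in which $K'$ lies in the graph of a $1$-Lipschitz function over some hyperplane. Take a finite smooth partition of unity $(\varphi_l)_l$ on $\overline{D}$ subordinate to such neighborhoods. Applying the Sobolev inequality to $\varphi_l\chi_E$ on both sides of the graph and summing over $l$, we find
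\[
|E|^\alpha\le C\,\Hd(\partial^*E\setminus K')+C_\delta|E|\quad\text{for all }E\subset D_Q,
\]
where $C$ is independent of $\delta$. Since $\eps C\le1$, \eqref{eq:two} yields
\[
\sum\nolimits_{i>m}\big(\eps|E_i^k|^\alpha-\Hd(\partial^*E_i^k\setminus K)\big)\le2\delta+C_\delta\sum\nolimits_{i>m}|E_i^k|.
\]
We let $k\to\infty$, then $m\to\infty$ using \eqref{eq:tail}, and finally $\delta\to0$. This shows that $(E_i)_i$ is a maximizer.

\step{III}{Properties of the maximizer} We use three competitors. The first is the trivial partition. Since $|E_i|\le\frac12|D|$ for $i\ge2$, inequality \eqref{eq:R2} for $D$ gives
\[
2\Hd(\Sigma)\le\eps\sum_{i\ge2}|E_i|^\alpha\le\eps M_0\sum_{i\ge2}\Hd(\partial^*E_i\setminus K_0)\le2\eps M_0\big(\Hd(\Sigma)+\Hd(K\setminus K_0)\big).
\]
Therefore
\begin{equation}\label{eq:cutcost}
\Hd(\Sigma)\le\tfrac\theta4\Hd(K_Q\setminus K_0).
\end{equation}

Next, for a ball $B=B_r(x)$ we compare with the partition formed by $D_Q\cap B$ and the sets $E_i\setminus B$. The subadditivity of $t\mapsto t^\alpha$ and the isoperimetric inequality give
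\[
2\Hd(\Sigma\cap B)\le2\Hd(\partial B)+\eps\sum\nolimits_i|E_i\cap B|^\alpha\le Cr^{d-1}+C\eps\,\Hd((\Sigma\cup K)\cap B).
\]
By \eqref{eq:KQ} we get $\Hd((\Sigma\cup K)\cap B)\le CM_0\theta^{-1}r^{d-1}$. As $K(E_i,J)\subset\Sigma\cup K$, this is \eqref{eq:R1} for $E_i$.

Finally, we split $E_i$ into $E$ and $E_i\setminus E$. For $0\le s\le t$ one has $s^\alpha+t^\alpha-(s+t)^\alpha\ge(2-2^\alpha)s^\alpha$. Hence
\[
\eps(2-2^\alpha)\min\{|E|,|E_i\setminus E|\}^\alpha\le2\Hd(\partial^*E\setminus K(E_i,J)),
\]
which is \eqref{eq:R2} with constant $CM_0\theta^{-1}$.

Let $(P_j)_j$ consist of the pieces of positive measure of the maximizers for all $Q$. Within $D^1\setminus J$, their boundaries lie in the sets $\Sigma$ and in the boundaries of the cubes of $\cS$. The area bound follows from \eqref{eq:cubecost}, \eqref{eq:KQ} and \eqref{eq:cutcost}. The total perimeter is then finite by \eqref{eq:two}.
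\end{proof}

\section{Derivation of the piecewise inequalities}\label{sec:korn}

In this section $C$ and $c$ depend only on $d$ and on the exponents, unless stated otherwise.

\subsection{From separation to rigidity}

\begin{definition}
Let $q\in(1,\infty)$, $N\ge2$ and $\gamma\in(0,1]$. We say that the \emph{separation property} $S_q(N,\gamma)$ holds if the following is true. Let $B$ be a ball of radius $r$, and let $\lambda>0$, $A\in\W$ and $w\in GSBV^q(B;\R^d)$ satisfy
\begin{equation}\label{eq:hyp}
\Hd(J_w)\le Nr^{d-1},\qquad\fint_B|\nabla w-A|^q\le\lambda^q,\qquad\fint_B\dist^q(\nabla w,\W)\le(\gamma\lambda)^q.
\end{equation}
Then for all Borel sets $X,Y\subset\R^{d\times d}$ with $\dist(X,Y)\ge\lambda/N$ there is a set $F\subset B$ of finite perimeter with
\begin{equation}\label{eq:sep}
\Hd\big((\partial^*F\cap B)\setminus J_w\big)\le\frac{r^{d-1}}N,\qquad|\{\nabla w\in X\}\setminus F|+|\{\nabla w\in Y\}\cap F|\le\frac{r^d}N.
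\end{equation}
\end{definition}

By scaling it suffices to verify this property on the unit ball.

\begin{theorem}\label{th:reg}
Let $p\in(1,\infty)$ and $q=\frac{1+p}2$. There is $\kappa=\kappa(d,p)\ge1$ with the following property. Let $P$ be $M$-regular relative to $J$, let $N=(2M)^\kappa$, and suppose that $S_q(N,\gamma)$ holds. Then for every $u\in\V^p(P,J)$ there is $A\in\W$ with
\[
\|\nabla u-A\|_{L^p(P)}\le N\gamma^{-1}\|\dist(\nabla u,\W)\|_{L^p(P)}.
\]
\end{theorem}

\begin{proof}
By scaling we assume $|P|=1$. We will require finitely many times that $N$ exceeds a constant times a power of $M$, and this determines $\kappa$. Let $K=K(P,J)$ and $f=\dist(\nabla u,\W)\chi_P$. For a given $A\in\W$ we set $g=|\nabla u-A|\chi_P$, and we extend $u$ by $x\mapsto Ax$ outside $P$ to a function $w$. Then $|\nabla w-A|=g$, $\dist(\nabla w,\W)=f$ and $J_w\subset K$. By \eqref{eq:R1} the first condition in \eqref{eq:hyp} holds on every ball.

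\step{I}{A local estimate} Let $\Lambda=C_2M^d$ with $C_2=C_2(d)$ large. Suppose that a ball $B_r$ satisfies $|B_r|\le\frac12$, $\fint_{B_r}g^q\le\lambda^q$ and $\fint_{B_r}f^q\le(\gamma\lambda)^q$. We claim that
\begin{equation}\label{eq:local}
|\{g>2\Lambda\lambda\}\cap B_{r/2}|\le3MN^{-1}r^d.
\end{equation}
Apply the separation property with $X=\{\xi:|\xi-A|>2\Lambda\lambda\}$ and $Y=\{\xi:|\xi-A|\le\Lambda\lambda\}$, and let $E=F\cap P$. By Chebyshev's inequality,
\[
|E|\le\Lambda^{-q}|B_r|+N^{-1}r^d\le\big(\tfrac r{4dM}\big)^d.
\]
As $\partial^*E\setminus K\subset\partial^*F\setminus J_w$, Lemma \ref{lem:geo}(ii) gives $|E\cap B_{r/2}|\le(2M/N)^{1/\alpha}r^d\le2MN^{-1}r^d$. With \eqref{eq:sep} this proves \eqref{eq:local}.

\step{II}{A reverse H\"older inequality} We show that for every $A\in\W$
\begin{equation}\label{eq:rh}
\|\nabla u-A\|_{L^p(P)}\le CM^d\big(\|\nabla u-A\|_{L^q(P)}+\gamma^{-1}\|f\|_{L^p}\big).
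\end{equation}
Let $\lambda>\lambda_0:=(2\cdot10^d)^{1/q}\|g\|_{L^q}$. For each Lebesgue point of $g^q$ in $\{g>2\Lambda\lambda\}$, take the largest ball centered there on which the mean of $g^q$ equals $\lambda^q$. Vitali's lemma gives disjoint such balls $B_i$ for which the balls $5B_i$ cover almost all of $\{g>2\Lambda\lambda\}$. We have $|10B_i|\le\frac12$ and $\fint_{10B_i}g^q\le\lambda^q$.

Let $\mathcal M$ be the uncentered maximal operator. Then $B_i\subset\{\mathcal M(g^q)\ge\lambda^q\}$. Moreover, either Step I applies to $10B_i$, or $5B_i\subset\{\mathcal M(f^q)>(\gamma\lambda)^q\}$. Consequently,
\[
|\{g>2\Lambda\lambda\}|\le CMN^{-1}|\{\mathcal M(g^q)\ge\lambda^q\}|+|\{\mathcal M(f^q)>(\gamma\lambda)^q\}|.
\]
For $\lambda\le\lambda_0$ we bound the left side by $1$. We multiply by $p\lambda^{p-1}$, integrate, and use that $\mathcal M$ is bounded on $L^{p/q}$. This gives
\[
\|g\|_{L^p}^p\le(2\Lambda)^p\big(\lambda_0^p+CMN^{-1}\|g\|_{L^p}^p+C\gamma^{-p}\|f\|_{L^p}^p\big).
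\]
Since $g\in L^p$, the middle term can be absorbed, and \eqref{eq:rh} follows.

\step{III}{Choice of the matrix} Now let $A$ minimize $\|\nabla u-A\|_{L^p(P)}$ in $\W$, and let $\sigma$ be the minimum. We may assume $\sigma>0$ and $\|f\|_{L^p}\le\gamma\sigma$. By Lemma \ref{lem:geo}(i), $\overline P$ lies in a ball $B$ of radius $R=3dM$. As $|B|\ge1$, the conditions \eqref{eq:hyp} hold on $B$ with $\lambda=\sigma$.

Let $G$ be a matrix whose entries are medians of the entries of $\nabla u$ on $P$. Apply the separation property with $X=\{\xi:\xi_{kl}\ge G_{kl}+\sigma/N\}$ and $Y=\{\xi:\xi_{kl}\le G_{kl}\}$, and let $E=F\cap P$. Then $|P\setminus E|\ge\frac12-R^d/N\ge\frac14$. On the other hand, \eqref{eq:R2} yields
\[
\min\{|E|,|P\setminus E|\}\le(MR^{d-1}/N)^{1/\alpha}\le R^d/N<\tfrac14.
\]
So $|E|\le R^d/N$, and $|\{\nabla u\in X\}\cap P|\le2R^d/N$. We argue in the same way for the opposite sign and for all entries. This gives a set $Z\subset P$ with
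\[
|Z|\le CM^dN^{-1}\le\tfrac12,\qquad|\nabla u-G|\le d\sigma/N\ \text{ on }P\setminus Z.
\]

Let $A'\in\W$ be closest to $G$. Averaging over $P\setminus Z$, we find $|G-A'|\le d\sigma/N+2\|f\|_{L^p}$ and $|G-A|\le C\sigma$. In particular $\|\nabla u-A'\|_{L^p(P)}\le C\sigma$, and H\"older's inequality on $Z$ gives
\[
\|\nabla u-A'\|_{L^q(P)}\le C(M^d/N)^{\frac1q-\frac1p}\sigma+2\|f\|_{L^p}.
\]
We insert this into \eqref{eq:rh} for $A'$, whose left side is at least $\sigma$. For $\kappa$ large we obtain $\sigma\le\frac12\sigma+CM^d\gamma^{-1}\|f\|_{L^p}$, and the assertion follows.
\end{proof}

\subsection{Separation by compactness}

\begin{lemma}\label{lem:soft}
For all $q\in(1,\infty)$ and $N\ge2$ there is $\gamma>0$ such that $S_q(N,\gamma)$ holds.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $w_k,A_k,\lambda_k,X_k,Y_k$ on the unit ball $B$ with $\gamma_k\to0$. We apply Theorem \ref{th:poinc} with $\rho=\frac1{2N}$ to $\lambda_k^{-1}(w_k-A_kx)$. This gives functions $u_k\in SBV^q(B;\R^d)$, bounded in $L^\infty$, with
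\begin{equation}\label{eq:uk}
\nabla u_k=\lambda_k^{-1}(\nabla w_k-A_k),\qquad\Hd(J_{u_k}\setminus J_{w_k})\le\tfrac1{2N}.
\end{equation}
Let $\W_k$, $X_k'$, $Y_k'$ be the images of $\W$, $X_k$, $Y_k$ under $\xi\mapsto\lambda_k^{-1}(\xi-A_k)$. Then $\dist(X'_k,Y'_k)\ge1/N$ and $\dist(\nabla u_k,\W_k)\to0$ in $L^q(B)$. We pass to subsequences without relabeling. By Theorem \ref{th:amb}, $u_k\to u$ a.e.\ and $\nabla u_k\rightharpoonup\nabla u$ in $L^q(B)$ for some $u\in SBV^q(B;\R^d)$.

\step{I}{Strong convergence} Fix $s\in(1,q)$. We show that $\nabla u_k\to\nabla u$ in $L^s(B)$. (This could also be deduced from the Young measure theory in \cite{Kr}.) Choose $t_k\to0$ with $|\{|u_k-u|\ge t_k\}|\to0$. Let $z_k$ be the componentwise truncation of $u_k-u$ at $\pm t_k$, extended by zero to $\R^d$. Then $\nabla z_k$ is bounded in $L^q$, $\nabla z_k-(\nabla u_k-\nabla u)\to0$ in $L^s(B)$, and $|D^sz_k|(\R^d)\le C(N)t_k$.

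Let $\mathbb P$ be the Helmholtz projection onto gradients, acting on rows. It is bounded on $L^q(\R^d)$ and of weak type $(1,1)$ \cite{St}. Write $\mathbb P\nabla z_k=\nabla v_k$ with $v_k\in W^{1,q}_{\rm loc}$. For a mollifier $\eta$, the field $\eta*Dz_k$ is a gradient, so
\[
(I-\mathbb P)(\eta*\nabla z_k)=-(I-\mathbb P)(\eta*D^sz_k).
\]
Letting $\eta$ shrink, we get $\|\nabla z_k-\nabla v_k\|_{L^{1,\infty}}\le C(N)t_k$. Since the same difference is bounded in $L^q$, we conclude that
\[
\nabla v_k-(\nabla u_k-\nabla u)\to0\quad\text{in }L^s(B).
\]

Theorem \ref{th:classical}(i) holds for $\W_k$ with the same constant. We apply it to $v_k+\xi x$ on a cube $Q\subset B$, where $\xi$ is any matrix. As $\fint_Q\nabla v_k\to0$, we obtain
\[
\limsup_k\|\nabla u_k-\nabla u\|_{L^s(Q)}\le C\limsup_k\|\dist(\nabla v_k+\xi,\W_k)\|_{L^s(Q)}\le C\|\nabla u-\xi\|_{L^s(Q)}.
\]
Now sum the $s$-th powers over finitely many small disjoint cubes which almost exhaust $B$, with $\xi=\fint_Q\nabla u$. The remaining set is handled by the $L^q$ bound. This proves the claim.

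\step{II}{The limit} If $\W=\R^{d\times d}_{\rm skew}$, then $\W_k=\W$ and $\nabla u\in\W$ a.e. If $\W=SO(d)$, we may assume $A_k\to A$ and $\lambda_k\to\lambda\in[0,\infty]$. Then, almost everywhere, $A^T\nabla u$ is skew if $\lambda=0$, $A+\lambda\nabla u\in SO(d)$ if $0<\lambda<\infty$, and $\nabla u=0$ if $\lambda=\infty$. In each case Theorem \ref{th:classical}(ii) and Lemma \ref{lem:hinge} give
\[
u=\sum\nolimits_ja_j\chi_{E_j}
\]
for a Caccioppoli partition $(E_j)_j$ and affine maps $a_j$ with gradients $\xi_j$, where each $\xi_i-\xi_j$ is zero or has rank at least two. After merging pieces, the maps $a_j$ are pairwise distinct. Hence $|\{|u-a_j|\le2t\}\setminus E_j|\to0$ as $t\to0$. We claim that also
\[
\phi_j(t):=\frac1t\int_{\{|u-a_j|\le2t\}}|\nabla u-\xi_j|=\sum_i\frac{|\xi_i-\xi_j|}t\,\big|E_i\cap\{|a_i-a_j|\le2t\}\big|\to0.
\]
By the rank condition, each term of the sum is $O(t)$. For $\xi_i\neq\xi_j$ choose a unit vector $\nu$ with $|(\xi_i-\xi_j)\nu|\ge d^{-1/2}|\xi_i-\xi_j|$. Each line in direction $\nu$ meets $\{|a_i-a_j|\le2t\}$ in length at most $Ct/|\xi_i-\xi_j|$. The lines meeting $E_i$ in positive length have $\Hd$-measure at most $\Hd(\partial^*E_i)$. So the $i$-th term is bounded by $C\Hd(\partial^*E_i)$, and the claim follows by dominated convergence.

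\step{III}{The separating set} Choose $j_0$ and then $t>0$ with
\[
\Big|B\setminus\bigcup_{j\le j_0}E_j\Big|\le\frac1{4N},\qquad\sum_{j\le j_0}\Big(\phi_j(t)+\big|\{|u-a_j|\le2t\}\setminus E_j\big|\Big)\le\frac1{4N}.
\]
By the coarea formula there are $t_j^k\in(t,2t)$ such that the sets $F_j^k=\{|u_k-a_j|<t_j^k\}$ have finite perimeter and
\[
\Hd\big((\partial^*F_j^k\cap B)\setminus J_{u_k}\big)\le\frac1t\int_{\{|u_k-a_j|\le2t\}}|\nabla u_k-\xi_j|.
\]
By Step I, the upper limit of the right side is at most $\phi_j(t)$. Moreover, $\limsup_k\sum_{j\le j_0}|F_j^k\triangle E_j|\le\frac1{4N}$.

Let $F^k$ be the union of the sets $F^k_j$ with $j\le j_0$ and $\dist(\xi_j,X_k')<\frac1{2N}$. By \eqref{eq:uk}, the first inequality in \eqref{eq:sep} holds for large $k$. Consider a point $x\in E_j$, $j\le j_0$, which lies in none of the sets $F_i^k\triangle E_i$ and satisfies $|\nabla u_k(x)-\xi_j|<\frac1{2N}$. Then $x\in F^k$ if $\nabla u_k(x)\in X_k'$, and $x\notin F^k$ if $\nabla u_k(x)\in Y'_k$. The other points have measure at most $\frac1{2N}+o(1)$. So $F^k$ satisfies \eqref{eq:sep} for large $k$, a contradiction.
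\end{proof}

\subsection{Separation with the optimal rate}

By Theorem \ref{th:reg} and Lemma \ref{lem:soft}, the inequalities hold on $M$-regular sets with some constant depending only on $d$, $p$ and $M$. We use this fact for one fixed value of $M$ to improve Lemma \ref{lem:soft}.

\begin{lemma}\label{lem:hard}
For $q\in(1,\infty)$ and $N\ge2$, property $S_q(N,\gamma)$ holds with $\gamma=\exp(-C\log^2N)$.
\end{lemma}

\begin{proof}
Let $B$ be the unit ball, and let $w,\lambda,X,Y$ be as in the definition.

\step{I}{Almost rigid pieces} Apply Theorem \ref{th:part} with $D=B$, $J_0=\emptyset$, $\Gamma=J_w$ and $\theta=1$. The resulting pieces $P_j$ are regular with a dimensional constant. By Theorem \ref{th:reg}, Lemma \ref{lem:soft} and Lemma \ref{lem:sob}, there are motions $a_j$ with gradients $A_j$ such that $v_j=(w-a_j)\chi_{P_j}$ satisfies
\begin{equation}\label{eq:vj}
\sum\nolimits_j|Dv_j|(\R^d)\le C\sum\nolimits_j\|\nabla w-A_j\|_{L^1(P_j)}\le C\gamma\lambda.
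\end{equation}
The uncracked interface $\Sigma=\bigcup_{i\ne j}(\partial^*P_i\cap\partial^*P_j)\setminus J_w$ has measure at most $N$. At $\Hd$-a.e.\ point of $\partial^*P_i\cap\partial^*P_j\cap\Sigma$ the two traces of $w$ agree. So $|a_i-a_j|$ is bounded there by the sum of the absolute values of the inner traces of $v_i$ and $v_j$. By \eqref{eq:vj} there is $\Sigma_0\subset\Sigma$ with $\Hd(\Sigma_0)\le\frac1{4N}$ and
\begin{equation}\label{eq:delta}
|a_i-a_j|\le\delta:=CN\gamma\lambda\quad\text{on }(\partial^*P_i\cap\partial^*P_j\cap\Sigma)\setminus\Sigma_0.
\end{equation}
Let $s_j=\diam\overline{P_j}$. Lemma \ref{lem:geo}(i) and the isoperimetric inequality give
\begin{equation}\label{eq:sizes}
\sum\nolimits_js_j^{d-1}\le CN,\qquad|P_j\cap B_s(x)|\ge cs^d\ \text{ for }x\in\overline{P_j},\ s\le s_j.
\end{equation}

\step{II}{Removing the hinges} Let $n=\lceil4N^2\rceil$. Choose $z_j\in\overline{P_j}$ and let $B_j$ be the ball with center $z_j$ and radius $2ns_j$. We call a pair $(i,j)$ \emph{close} if $s_i\ge s_j$ and $\overline{P_i}\cap B_j\ne\emptyset$. By \eqref{eq:sizes}, for each $j$ there are at most $Cn^d$ such indices $i$.

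For a close pair with $A_i\ne A_j$, let $\Pi_{ij}$ be the subspace from Lemma \ref{lem:hinge}, and put
\[
T_{ij}=\{x\in B_j:\dist(x,\Pi_{ij})<\tau s_j\},\qquad\tau=c\,n^{2-2d}N^{-2}.
\]
This set is open and convex, with perimeter and volume at most $C\tau n^{d-2}s_j^{d-1}$. For $c$ small, \eqref{eq:sizes} shows that the union $Z$ of all $T_{ij}$ satisfies
\begin{equation}\label{eq:Z}
\Hd(\partial^*Z)\le\tfrac1{4N},\qquad|Z|\le\tfrac1{4N}.
\end{equation}
With $L=Cn^2\tau^{-1}$, Lemma \ref{lem:hinge} gives for every close pair
\begin{equation}\label{eq:generic}
s_j|A_i-A_j|+\sup_{B_j}|a_i-a_j|\le\frac Ln\,|a_i(x)-a_j(x)|\quad\text{for all }x\in B_j\setminus Z.
\end{equation}
For $A_i=A_j$ this is trivial.

\step{III}{Chains} A \emph{joint} of $i$ and $j$ is a point $x\in(\overline{P_i}\cap\overline{P_j})\setminus Z$ with $|a_i(x)-a_j(x)|\le\delta$. A \emph{chain} of length $m$ is a sequence $j_0,\dots,j_m$ such that $j_{h-1}$ and $j_h$ have a joint $x_h$ for $h=1,\dots,m$. We show that chains of length $m\le n$ satisfy
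\begin{equation}\label{eq:chain}
\min\{s_{j_0},s_{j_m}\}\,|A_{j_0}-A_{j_m}|\le nL^{2+\log_2n}\delta.
\end{equation}
In this step we abbreviate the index $j_h$ by $h$.

Call $(k,l)$ with $k<l$ an \emph{arch} if $s_h\le\min\{s_k,s_l\}$ for all $k<h<l$. An index $\iota\in\{k,l\}$ with $s_\iota=\min\{s_k,s_l\}$ is called a \emph{smaller end}. The joints $x_{k+1},\dots,x_l$ have distance at most $ns_\iota$ from $z_\iota$. So they lie in $B_\iota\setminus Z$, and \eqref{eq:generic} applies to the two ends of the arch. We prove by induction on $t\ge0$ that
\begin{equation}\label{eq:arch}
s_\iota|A_k-A_l|+\sup_{B_\iota}|a_k-a_l|\le L^{t+1}\delta
\end{equation}
for every arch with $l-k\le2^t$ and every smaller end $\iota$.

For $l=k+1$ this is \eqref{eq:generic} at the joint $x_l$. Otherwise choose $h$ with $k<h<l$ such that $h-k$ and $l-h$ are at most $2^{t-1}$, and let $x=x_h$. Set $h_0=h$, and let $h_{\nu+1}$ be the first index after $h_\nu$ with $s_{h_{\nu+1}}\ge s_{h_\nu}$. As $(k,l)$ is an arch, this sequence reaches $l$, where we stop. Each $(h_\nu,h_{\nu+1})$ is an arch of length at most $2^{t-1}$ with smaller end $h_\nu$. All pieces with index between $h$ and $h_\nu$ have diameter at most $s_{h_\nu}$, so $x\in B_{h_\nu}$. The induction hypothesis gives $|a_{h_\nu}(x)-a_{h_{\nu+1}}(x)|\le L^t\delta$, and hence
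\[
|a_h(x)-a_l(x)|\le(l-h)L^t\delta.
\]
Going backwards from $h$ in the same way, we get $|a_h(x)-a_k(x)|\le(h-k)L^t\delta$. Thus $|a_k(x)-a_l(x)|\le nL^t\delta$, and \eqref{eq:generic} at $x$ yields \eqref{eq:arch}.

To deduce \eqref{eq:chain}, consider the indices $h$ with $s_h\ge\min\{s_0,s_m\}$. Any two consecutive ones form an arch. We sum \eqref{eq:arch} over these arches, with $t=\lceil\log_2n\rceil$.

\step{IV}{The separating set} Call $j$ \emph{large} if $s_j\ge cN^{-2}$. For $c$ small, \eqref{eq:sizes} shows that the other pieces have total volume at most $\frac1{4N}$. Both $n$ and $L$ are bounded by $N^C$. So if $\gamma=\exp(-C\log^2N)$ with $C$ large, \eqref{eq:chain} implies
\begin{equation}\label{eq:large}
|A_i-A_j|<\tfrac\lambda{3N}\quad\text{for large $i,j$ joined by a chain of length at most $n$.}
\end{equation}
Let $I_0$ be the set of large $j$ with $\dist(A_j,X)\le\frac\lambda{3N}$. Let $I_h$ be the set of indices joined to $I_0$ by a chain of length at most $h$, and put $U_h=\bigcup_{j\in I_h}P_j$.

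By \eqref{eq:delta}, $\Hd$-a.e.\ point of $\Sigma_h:=(\partial^*U_h\cap\Sigma)\setminus(\Sigma_0\cup Z)$ is a joint of the two adjacent pieces. One of their indices lies in $I_h$ and the other one in $I_{h+1}\setminus I_h$. The sets $\Sigma_h$ are therefore essentially disjoint, and there is $h<n$ with $\Hd(\Sigma_h)\le N/n\le\frac1{4N}$. Let $F=U_h\setminus Z$. Since $Z$ is open,
\[
(\partial^*F\cap B)\setminus J_w\subset\Sigma_h\cup\Sigma_0\cup\partial^*Z,
\]
which gives the first inequality in \eqref{eq:sep}.

Let $j$ be large and $x\in P_j\setminus Z$ with $|\nabla w(x)-A_j|\le\frac\lambda{3N}$. If $\nabla w(x)\in X$, then $j\in I_0$ and $x\in F$. If $\nabla w(x)\in Y$, then $\dist(A_j,X)\ge\frac{2\lambda}{3N}$. In this case $j\notin I_h$ by \eqref{eq:large}, and so $x\notin F$. By \eqref{eq:vj} and \eqref{eq:Z}, the remaining points have measure at most $\frac1{2N}+CN\gamma\le\frac1N$.
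\end{proof}

Theorem \ref{th:reg} and Lemma \ref{lem:hard} together give the following.

\begin{corollary}\label{cor:reg}
Let $p\in(1,\infty)$ and let $P$ be $M$-regular relative to $J$. Then for every $u\in\V^p(P,J)$ there is $A\in\W$ with
\[
\|\nabla u-A\|_{L^p(P)}\le\exp\big(C\log^2(2M)\big)\|\dist(\nabla u,\W)\|_{L^p(P)}.
\]
\end{corollary}

\subsection{Density argument and proof of Theorem \ref{th:main}}\label{sec:density}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Theorem \ref{th:part} with $D=\Omega$, $J_0=\emptyset$ and $\Gamma=J$. The partition satisfies \eqref{eq:budget}, and its pieces are $M$-regular relative to $J$ with $M=C(\Omega)\theta^{-1}$.

It suffices to know that $u|_{P_j}\in\V^p(P_j,J)$ for all $j$. Indeed, Corollary \ref{cor:reg} then gives \eqref{eq:korn} and \eqref{eq:rig}. Lemma \ref{lem:sob} applied to $u-A_jx$ provides translations $b_j$ for which $\sum_j(u-a_j)\chi_{P_j}$ converges in the $BV$ norm and \eqref{eq:lower} holds. As $J_v\subset J\cup\bigcup_j\partial^*P_j$, we obtain $v\in SBV^p(\Omega;\R^d)$.

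In case (2) the inclusion $u|_{P_j}\in\V^p(P_j,J)$ is clear. In case (1), fix a piece $P$ and let $K=K(P,J)$. Take $u_k$ from Theorem \ref{th:dense} and put $\Gamma_k=J_{u_k}\setminus J$, so that $\Hd(\Gamma_k)\to0$. Theorem \ref{th:part} with $D=P$, $J_0=J$, $\Gamma=\Gamma_k$ and $\theta=1$ gives partitions $(P_i^k)_i$ of $P$ into sets which are $CM$-regular relative to $J\cup\Gamma_k$. We order them by volume. Outside $K$, their boundaries together with $\Gamma_k$ have measure at most $2\Hd(\Gamma_k)$. By \eqref{eq:R2} for $P$ and \eqref{eq:two},
\[
|P\setminus P_1^k|^\alpha\le\sum\nolimits_{i\ge2}|P_i^k|^\alpha\le4M\,\Hd(\Gamma_k)\to0.
\]

We have $u_k|_{P_1^k}\in\V^p(P_1^k,J\cup\Gamma_k)$. By Corollary \ref{cor:reg} and Lemma \ref{lem:sob}, there are infinitesimal rigid motions $a^k$ such that $w_k=(u_k-a^k)\chi_{P_1^k}$ and $\nabla w_k$ are bounded in $L^p$. Moreover, $\Hd(J_{w_k}\setminus K)\to0$. Since $u_k$ converges in measure, the affine maps $a^k$ are uniformly bounded on subsets of $P$ of measure $\frac12|P|$. Hence their coefficients are bounded, and $a^k\to a$ along a subsequence. Then $w_k\to(u-a)\chi_P$ in measure. Theorem \ref{th:amb}, applied on a large ball, shows that this limit belongs to $GSBV^p$ and has its jump set in $K$. Therefore $u|_P\in\V^p(P,J)$.
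\end{proof}

\section{Proof of further results}\label{sec:further}

\subsection{Optimality of the constant}

The example is a hinge built from smaller hinges. A joint between two rigid bodies is sliced into thin ribbons, each ribbon is made rigid except for three small joints, and the procedure is repeated. In each round the crack length grows by a bounded factor, while the strained area shrinks by a large one.

\begin{proof}[Proof of Theorem \ref{th:opt}]
Fix an integer $k\ge3$ and let $h=2^{-k}$. The constants below do not depend on $k$.

\step{I}{Geometry} We start in the plane. The only interval of generation $0$ is $[0,1]$. An interval $[y,y+h^j]$ of generation $j<k$ has three children
\[
[y+\tfrac i4h^j,\ y+\tfrac i4h^j+h^{j+1}],\qquad i=1,2,3.
\]
Let $G\colon\R\to\R$ be the Lipschitz function with $G(0)=0$ whose derivative is $1$ on each gap between a first and a second child, $-1$ on each gap between a second and a third child, and $0$ elsewhere. It takes the same value at both ends of each of our intervals. The shear $\Psi(x)=(x_1,x_2+G(x_1))$ preserves area and is bi-Lipschitz with a universal constant.

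A \emph{cell} of generation $j$ is a set $S=\Psi(I\times H)$, where $I$ is an interval of generation $j$ and $H=[mh^j,(m+1)h^j]\subset[0,1]$ with $m\in\mathbb Z$. For $j<k$, dividing $H$ into $1/h$ equal parts divides $S$ into \emph{ribbons}. Each ribbon contains three cells $S_1,S_2,S_3$ of generation $j+1$. Their lower left corners $z_1,z_2,z_3$ satisfy
\[
z_2-z_1=h^j\big(\tfrac14,\tfrac14-h\big),\qquad z_3-z_2=h^j\big(\tfrac14,h-\tfrac14\big),
\]
so they form a uniformly nondegenerate triangle. With $x^\perp=(-x_2,x_1)$, every planar infinitesimal rigid motion $a$ can therefore be written as
\begin{equation}\label{eq:three}
a(x)=\sum\nolimits_{i=1}^3\omega_i(x-z_i)^\perp,\qquad|\omega_i|\le Ch^{-j}\|a\|_{L^\infty(S)}.
\end{equation}

\step{II}{The displacement} To each cell $S$ we assign infinitesimal rigid motions $a_S^-$ and $a_S^+$, which will be the values of $u$ on its left and right side. In generation $0$ we take $a^-=0$ and $a^+=x^\perp$. We set $u=a^-$ on $\Psi((-1,0)\times(0,1))$ and $u=a^+$ on $\Psi((1,2)\times(0,1))$.

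Given a cell $S$ of generation $j<k$ and one of its ribbons, apply \eqref{eq:three} to $a_S^+-a_S^-$. Put $b_0=a_S^-$ and $b_i=b_{i-1}+\omega_i(x-z_i)^\perp$, so that $b_3=a_S^+$. On the four parts of the ribbon outside $S_1,S_2,S_3$ we let $u$ be $b_0,\dots,b_3$, from left to right. We set $a_{S_i}^-=b_{i-1}$ and $a_{S_i}^+=b_i$. Since $\diam S_i\le3h^{j+1}$, induction gives
\[
\|a_S^+-a_S^-\|_{L^\infty(S)}\le C^{j+1}h^j\quad\text{for all cells of generation }j.
\]
On a cell $S$ of generation $k$ above $[y,y+h^k]$ we finally set
\[
u=a_S^-+h^{-k}(x_1-y)(a_S^+-a_S^-).
\]
Thus $|e(u)|\le C^{k+1}$ on these cells, whose total area is $(3h)^k$, and $e(u)=0$ elsewhere. The function $u$ is continuous across all vertical interfaces. It jumps only on upper and lower sides of ribbons, whose total length is at most $C\sum_{j<k}3^jh^j\cdot h^{-j-1}\le C6^k$.

For $d>2$ we let $\Psi$ act as the identity on $x_3,\dots,x_d$, take $u$ independent of these variables, and give it vanishing components $u_3,\dots,u_d$. This defines $u$ on $D=\Psi((-1,2)\times(0,1)^{d-1})$. The statement is invariant under translations and dilations, so we may assume $\overline D\subset\Omega$. We extend $u$ by zero. Then $u\in SBV^p(\Omega;\R^d)$, $\nabla u$ is bounded, and
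\begin{equation}\label{eq:ex}
\Hd(J_u)\le C6^k,\qquad\|e(u)\|_{L^p(\Omega)}\le C^k\,2^{-k^2/p}.
\end{equation}

\step{III}{The lower bound} Suppose that $\theta6^k\le c_0$ with $c_0=c_0(d)$ small. Let $(P_j)_j$ satisfy \eqref{eq:budget} with $J=J_u$, and put $\Sigma=\bigcup_j(\partial^*P_j\cap D)\setminus J_u$. Then $\Hd(\Psi^{-1}(\Sigma))\le\frac12$. The set $\Psi^{-1}(J_u\cap D)$ lies in finitely many hyperplanes $\{x_2={\rm const}\}$. Hence the segment $(-1,2)\times\{x'\}$ misses $\Psi^{-1}(\Sigma\cup J_u)$ for a set of $x'\in(0,1)^{d-1}$ of measure at least $\frac12$.

Bi-Lipschitz maps preserve essential boundaries. By the slicing theory for sets of finite perimeter \cite[Section 3.11]{AFP}, almost every such segment is therefore essentially contained in a single set $\Psi^{-1}(P_j)$. On its first third $(\nabla u)\circ\Psi$ vanishes, and on its last third it is a constant matrix of norm $\sqrt2$. By Fubini's theorem and H\"older's inequality,
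\begin{equation}\label{eq:exlow}
\Big\|\nabla u-\sum\nolimits_jA_j\chi_{P_j}\Big\|_{L^p(D)}\ge c
\end{equation}
for any matrices $A_j$. Given a small $\theta$, we take the largest $k$ with $\theta6^k\le c_0$. Then $k\ge c\log(1/\theta)$, and the first assertion follows from \eqref{eq:ex} and \eqref{eq:exlow}.

For the nonlinear statement consider $x+tu$ with $t>0$ small. This function has the same jump set, and \eqref{eq:exlow} holds for it with $ct$ on the right. It remains to note that $\dist(I+t\nabla u,SO(d))\le t|e(u)|+Ct^2|\nabla u|^2$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:infty}]
Extend $u$ by zero to a ball containing $\overline\Omega$. The extension is in $GSBD^p$ and jumps only on $J=J_u\cup\partial\Omega$. Apply Theorem \ref{th:main} on the ball with $\theta/2$, and intersect the pieces with $\Omega$. By scaling, the constant in \eqref{eq:korn} depends only on $d$, $p$ and $\theta$. Now apply Theorem \ref{th:poinc} with $\rho/2$ to the resulting function $v$ on $\Omega$, and pass to the common refinement of the two partitions. This does not change $\nabla v$, and the $L^\infty$ bound follows from H\"older's inequality.
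\end{proof}

For the last proof we need the following consequence of \cite[Theorem 2.1]{FL}, obtained by extending all functions by zero and arguing componentwise. Let $w_k,w\in SBV^p(\Omega;\R)$ with $w_k\to w$ in $L^1$, and let $\|w_k\|_{L^\infty}+\|\nabla w_k\|_{L^p}+\Hd(J_{w_k})$ be bounded. Then for each bounded $\phi\in SBV^p(\Omega;\R^d)$ there are, along a subsequence, $\phi_k\in SBV^p(\Omega;\R^d)$ with
\begin{equation}\label{eq:FL}
\phi_k\to\phi\text{ in }L^1,\quad\nabla\phi_k\to\nabla\phi\text{ in }L^p,\quad\Hd\big((J_{\phi_k}\setminus J_{w_k})\setminus(J_\phi\setminus J_w)\big)\to0.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:jt}]
By Theorem \ref{th:dense} and a diagonal argument we may assume that $\phi\in SBV^p(\Omega;\R^d)$ is bounded. It then suffices to show the following for each $\eta>0$: every subsequence has a further subsequence along which the assertion holds with an error of at most $2\eta$ in the last limit.

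Apply Theorem \ref{th:main} to $u_k$ with $J=J_{u_k}$ and a fixed small $\theta$, so that the additional cuts $\Sigma_k$ satisfy $\Hd(\Sigma_k)\le\eta$. Along a subsequence, the ordered partitions $(P_j^k)_j$ converge to a Caccioppoli partition $(P_j)_j$. By the local structure of Caccioppoli partitions, we can choose $j_0$ such that $|P_j|>0$ for $j\le j_0$ and $G=\bigcup_{j\le j_0}P_j$ satisfies
\[
\Hd\big(J_u\setminus(G^1\cup\partial^*G)\big)\le\eta.
\]
Let $G_k=\bigcup_{j\le j_0}P_j^k$. The functions $u_k-\sum_ja_j^k\chi_{P_j^k}$ are bounded in $L^p$ by \eqref{eq:korn} and \eqref{eq:lower}. As in Section \ref{sec:density}, it follows that the motions $a_j^k$ with $j\le j_0$ are bounded. So $\|\nabla u_k\|_{L^p(G_k)}$ is bounded.

By Fubini's theorem there is a unit vector $\xi$ with $(u^+-u^-)\cdot\xi\ne0$ at $\Hd$-a.e.\ point of $J_u$. Define
\[
w_k=\arctan(\xi\cdot u_k)\chi_{G_k}+2\chi_{\Omega\setminus G_k},\qquad w=\arctan(\xi\cdot u)\chi_G+2\chi_{\Omega\setminus G}.
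\]
These functions satisfy the assumptions for \eqref{eq:FL}, where $w\in SBV^p$ by Theorem \ref{th:amb}. We have $J_{w_k}\subset J_{u_k}\cup\Sigma_k$. Since $|\arctan|\le\frac\pi2<2$, we also have $J_w\supset J_u\cap(G^1\cup\partial^*G)$, and so $\Hd(J_u\setminus J_w)\le\eta$. With $\phi_k$ from \eqref{eq:FL},
\[
(J_{\phi_k}\setminus J_{u_k})\setminus(J_\phi\setminus J_u)\subset\big((J_{\phi_k}\setminus J_{w_k})\setminus(J_\phi\setminus J_w)\big)\cup\Sigma_k\cup(J_u\setminus J_w).
\]
The measure of the right side is at most $2\eta+o(1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{CP} L.~A.~Caffarelli, I.~Peral. On $W^{1,p}$ estimates for elliptic equations in divergence form. Comm. Pure Appl. Math. 51 (2-part issue 1) (1998), 1--21.

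\bibitem{CCS} F.~Cagnetti, A.~Chambolle, L.~Scardia. Korn and Poincar\'e-Korn inequalities for functions with a small jump set. Math. Ann. 383 (2022), 1179--1216.

\bibitem{CCF} A.~Chambolle, S.~Conti, G.~Francfort. Korn-Poincar\'e inequalities for functions with a small jump set. Indiana Univ. Math. J. 65 (2016), 1373--1399.

\bibitem{CC} A.~Chambolle, V.~Crismale. A density result in $GSBD^p$ with applications to the approximation of brittle fracture energies. Arch. Ration. Mech. Anal. 232 (2019), 1329--1378.

\bibitem{CGP} A.~Chambolle, A.~Giacomini, M.~Ponsiglione. Piecewise rigidity. J. Funct. Anal. 244 (2007), 134--153.

\bibitem{Co} S.~Conti. Lecture notes on geometric rigidity and Korn's inequality in elasticity. arXiv:2612.14730.

\bibitem{CFI} S.~Conti, M.~Focardi, F.~Iurlano. Integral representation for functionals defined on $SBD^p$ in dimension two. Arch. Ration. Mech. Anal. 223 (2017), 1337--1374.

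\bibitem{CS} S.~Conti, B.~Schweizer. Rigidity and Gamma convergence for solid-solid phase transitions with $SO(2)$ invariance. Comm. Pure Appl. Math. 59 (2006), 830--868.

\bibitem{DM} G.~Dal Maso. Generalised functions of bounded deformation. J. Eur. Math. Soc. 15 (2013), 1943--1997.

\bibitem{DFT} G.~Dal Maso, G.~A.~Francfort, R.~Toader. Quasistatic crack growth in nonlinear elasticity. Arch. Ration. Mech. Anal. 176 (2005), 165--225.

\bibitem{DS} G.~David, S.~Semmes. Quasiminimal surfaces of codimension 1 and John domains. Pacific J. Math. 183 (1998), 213--277.

\bibitem{FL} G.~A.~Francfort, C.~J.~Larsen. Existence and convergence for quasi-static evolution in brittle fracture. Comm. Pure Appl. Math. 56 (2003), 1465--1500.

\bibitem{FM} G.~A.~Francfort, J.-J.~Marigo. Revisiting brittle fracture as an energy minimization problem. J. Mech. Phys. Solids 46 (1998), 1319--1342.

\bibitem{Fr17} M.~Friedrich. A Korn-type inequality in SBD for functions with small jump sets. Math. Models Methods Appl. Sci. 27 (2017), 2461--2484.

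\bibitem{Fr18} M.~Friedrich. A piecewise Korn inequality in SBD and applications to embedding and density results. SIAM J. Math. Anal. 50 (2018), 3842--3918. arXiv:1604.08416.

\bibitem{FrJ} M.~Friedrich. On a decomposition of regular domains into John domains with uniform constants. arXiv:1605.00130.

\bibitem{FSc} M.~Friedrich, B.~Schmidt. A quantitative geometric rigidity result in SBD. arXiv:1503.06821.

\bibitem{FSo} M.~Friedrich, F.~Solombrino. Quasistatic crack growth in 2d-linearized elasticity. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 27--64.

\bibitem{FJM} G.~Friesecke, R.~D.~James, S.~M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. Comm. Pure Appl. Math. 55 (2002), 1461--1506.

\bibitem{Kr} J.~Kristensen. Lower semicontinuity in spaces of weakly differentiable functions. Math. Ann. 313 (1999), 653--710.

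\bibitem{LR} T.~Leighton, S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. J. ACM 46 (1999), 787--832.

\bibitem{Ma} V.~Maz'ya. \emph{Sobolev spaces with applications to elliptic partial differential equations}. Springer, 2011.

\bibitem{Or} D.~Ornstein. A non-inequality for differential operators in the $L^1$ norm. Arch. Ration. Mech. Anal. 11 (1962), 40--49.

\bibitem{St} E.~M.~Stein. \emph{Singular integrals and differentiability properties of functions}. Princeton University Press, 1970.

\end{thebibliography}

\end{document}
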